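\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\grad}{grad}

\title[Holonomy of closed and spatially compact Lorentzian manifolds]{The holonomy algebras of closed and of spatially compact Lorentzian manifolds}
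\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension, which Lorentzian holonomy algebras occur on closed manifolds and which occur on globally hyperbolic manifolds with a compact Cauchy hypersurface. The local classification contains two coupled families, known as types 3 and 4. We prove that neither occurs on a closed manifold and that every other algebra does. Consequently, the restricted holonomy group of a closed Lorentzian manifold is a closed subgroup of the Lorentz group, a statement which is false locally. In the spatially compact case type 4 is again impossible, whereas type 3 occurs precisely when the coupling involves only full unitary factors. The proofs express the curvature through the derived one-forms of an isotropic coframe and average it along the possibly dense leaves of the null foliation. No field equation, completeness or analyticity is assumed.
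\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Main results and goals}

This article concerns the global realization problem for Lorentzian holonomy. The holonomy algebras of Lorentzian manifolds are classified, and each of them is realized by a local metric. An algebra which is indecomposable but not irreducible preserves a null line and belongs to one of four types, recalled in Theorem \ref{thm:local}. Types 1 and 2 are semidirect products built from a Riemannian holonomy algebra $\fh$. In types 3 and 4 the center of $\fh$ is \emph{coupled} to the boosts or to the null rotations, a phenomenon with no Riemannian counterpart.

Every Riemannian holonomy algebra occurs on a closed manifold, by the work of Yau, Beauville and Joyce \cite{Joyce}. Our goal is to answer the corresponding Lorentzian question, for both natural notions of compactness. We call a Lorentzian manifold \emph{spatially compact} if it is globally hyperbolic with a compact Cauchy hypersurface.

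\begin{thm}
\label{thm:closed}
A Lorentzian holonomy algebra is the holonomy algebra of a closed Lorentzian manifold if and only if its Lorentzian factor is not of type 3 or 4.
\end{thm}

\begin{thm}
\label{thm:spatial}
A Lorentzian holonomy algebra is the holonomy algebra of a spatially compact Lorentzian manifold if and only if its Lorentzian factor is not of type 4 and, when it is of type 3, the coupling $\varphi\colon\fh\to\R$ vanishes on every irreducible factor of $\fh$ which is not of the form $\fu(m)\subset\so(2m)$.
\end{thm}

Borel and Lichnerowicz proved that restricted Riemannian holonomy groups are closed \cite{BL}. This fails in Lorentzian signature \cite{BBI}, even for spatially compact manifolds, see Remark \ref{rem:nonclosed}. Theorem \ref{thm:closed} restores it on closed manifolds.

\begin{cor}
\label{cor:closedgroup}
The restricted holonomy group of a closed Lorentzian manifold is the identity component of a real algebraic subgroup of the Lorentz group. In particular, it is closed.
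\end{cor}

In Section \ref{sec:coframes} we translate each coupling into an identity between curvature forms. It singles out a one-form $\beta$ which is closed along the leaves of the null foliation $\cF$ and cannot vanish identically. The leaves may be dense, so in Section \ref{sec:averaging} we prove a divergence theorem which replaces integration over a single leaf. In Section \ref{sec:obstructions} we obtain the obstructions, each in two stages. First, averaging the Bianchi identity along a flat direction shows that $\beta$, or the relevant component of the curvature, is parallel along the leaves. Second, a parallel component produces a leafwise divergence with a strict sign, which compactness forbids. Section \ref{sec:realization} constructs the metrics realizing the remaining algebras.

\begin{table}[htbp]
\centering
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|}
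\hline
\textbf{Lorentzian factor} & \textbf{Closed} & \textbf{Spatially compact}\\
\hline
Trivial, $\so(1,k)$, types 1 and 2 & always & always\\
\hline
Type 3 & never (Theorem \ref{thm:flatL}) & unitary couplings only (Theorem \ref{thm:symmetric})\\
\hline
Type 4 & never (Theorem \ref{thm:type4}) & never (Theorem \ref{thm:type4})\\
\hline
\end{tabular}
\end{table}

\subsection*{Relation to prior work}

The four types were found by B\'erard-Bergery and Ikemakhen \cite{BBI}. Leistner \cite{Leistner} proved that $\fh$ is a Riemannian holonomy algebra, and Galaev \cite{GalaevMetrics} realized every candidate locally. The construction of global models with prescribed holonomy is discussed in the surveys \cite{GL,Baum}. Globally hyperbolic examples were obtained by Baum and M\"uller \cite{BM} and, for all four types and a large class of algebras $\fh$, by Bazaikin \cite{Bazaikin}. Schliebner \cite{Schliebner} constructed complete non-compact examples of type 4. Closed examples of types 1 and 2 are known, see \cite{Baum,Laerz}, and we claim no novelty for them. To our knowledge, neither a closed example of type 3 or 4 nor an obstruction to its existence was previously known.

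Our method comes from the compact rigidity theorem of Shahbazi \cite[Section 4.6]{Shahbazi} for supersymmetric Neveu--Schwarz solutions in four dimensions. There the curvature is the differential of the derived one-forms of an isotropic coframe, its rows are closed along a foliation of the Cauchy hypersurface, and they are shown to vanish by a leafwise Bochner and averaging argument which allows dense leaves. We follow that scheme, with the holonomy coupling in place of the field equations. The leaves in \cite{Shahbazi} are flat surfaces and the null direction is parallel. Here the leaves are curved and of any dimension, the null line need not have a parallel section, and on a closed manifold it admits no global cross-section. We therefore give independent proofs. The rectangle used in Lemma \ref{lemma:shear} is a variant of the ribbon argument of Moncrief and Isenberg, see \cite{GM}. Surfaces ruled by the null direction are also used by Mehidi and Zeghib \cite{MZ}.

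Throughout, manifolds are smooth and connected, $R(A,B)=[\nabla_A,\nabla_B]-\nabla_{[A,B]}$ and $R(A,B,C,E)=g(R(A,B)C,E)$. For endomorphisms of a Euclidean space with orthonormal basis $(e_a)$ we set $\la B,B'\ra=\sum_a\la Be_a,B'e_a\ra$.

\section{Parallel null lines and isotropic coframes}
\label{sec:coframes}

In this section we recall the local classification and reformulate the coupled types as curvature identities.

\subsection{Lorentzian holonomy algebras}

Write Minkowski space as $\R\ell\oplus\R^n\oplus\R\nu$, where $\ell,\nu$ are null, orthogonal to $\R^n$, and satisfy $g(\ell,\nu)=1$. The stabilizer of $\R\ell$ in $\so(1,n+1)$ consists of the triples $(a,B,X)\in(\R\oplus\so(n))\ltimes\R^n$, acting by:
\begin{equation*}
\ell\mapsto a\ell,\qquad \nu\mapsto -a\nu+X,\qquad Y\mapsto BY-\la X,Y\ra\ell\quad (Y\in\R^n).
\end{equation*}

\begin{thm}[\cite{Wu,DO,BBI,Leistner}]
\label{thm:local}
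The holonomy algebra of a Lorentzian manifold is a direct sum $\fg\oplus\fk$ acting on the orthogonal sum of a Lorentzian and a Euclidean space, where $\fk$ is a Riemannian holonomy algebra. The Lorentzian factor $\fg$ is the zero algebra of a timelike line, or $\so(1,k)$ with $k\geq1$, or one of the following, where $n\geq 1$ and $\fh\subset\so(n)$ is a Riemannian holonomy algebra:
\begin{enumerate}
\item $(\R\oplus\fh)\ltimes\R^n$;
\item $\fh\ltimes\R^n$;
\item $\{(\varphi(B),B,X):B\in\fh,\ X\in\R^n\}$, where $\varphi\colon\fh\to\R$ is linear, nonzero and vanishes on $[\fh,\fh]$;
\item $\{(0,B,X+\psi(B)):B\in\fh,\ X\in\R^m\}$, where $0<m<n$, $\fh\subset\so(m)$, and $\psi\colon\fh\to\R^{n-m}$ is linear, surjective and vanishes on $[\fh,\fh]$.
\end{enumerate}
\end{thm}

We will use the following facts about a Riemannian holonomy algebra $\fh$. The first two can be found in \cite{Joyce}, and the third is proven in \cite{GalaevP}.
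\begin{enumerate}
\item[(H1)] We have $\fh=\bigoplus_j\fh_j$ and $\R^n=E_0\oplus\bigoplus_jE_j$, where $\fh_j$ acts irreducibly on $E_j$ and trivially on the other summands. The center of $\fh_j$ is zero or is spanned by a complex structure $J_j$ on $E_j$. In the second case $\fh_j$ is either $\fu(m)$ or the isotropy algebra of an irreducible compact Hermitian symmetric space other than $\mathbb{CP}^m$. We call the latter a \emph{symmetric K\"ahler factor}.
\item[(H2)] The algebra $\fh$ is the holonomy algebra of a closed Riemannian manifold.
\item[(H3)] Let $\fh_j$ be a symmetric K\"ahler factor and let $R^j$ be the curvature tensor of its symmetric space, normalized by $\sum_aR^j(y,e_a)e_a=y$. If a linear map $P\colon E_j\to\fh_j$ satisfies:
\begin{equation}
\label{eq:cyclic}
\la P(X)Y,Z\ra+\la P(Y)Z,X\ra+\la P(Z)X,Y\ra=0,
\end{equation}
then $P=R^j(y,\cdot)$, where $y=\sum_aP(e_a)e_a$.
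\end{enumerate}
The values of $R^j$ span $\fh_j$, and its holomorphic sectional curvature is positive. By (H3), it is the only $\fh_j$-valued curvature tensor with this normalization, so it is invariant under the normalizer of $\fh_j$.

\subsection{The structure equations}

Let $(M,g)$ have dimension $n+2$ and carry a parallel null line bundle $L$ with a nowhere vanishing section $\ell$. Choose a null vector field $\nu$ with $g(\ell,\nu)=1$. Let $S=\{\ell,\nu\}^\perp$, let $\theta\colon TM\to S$ be the orthogonal projection, and set $u=g(\ell,\cdot)$ and $v=g(\nu,\cdot)$. We call $(u,v,\theta)$ an \emph{isotropic coframe}. There are a one-form $\omega$, an $S$-valued one-form $\kappa$ and a metric connection $D$ on $S\simeq L^\perp/L$ such that:
\begin{equation*}
\nabla\ell=\omega\otimes\ell,\qquad \nabla\nu=-\omega\otimes\nu+\kappa,\qquad \nabla X=DX-\la\kappa,X\ra\otimes\ell\quad(X\in\Gamma(S)).
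\end{equation*}
The vanishing of the torsion reads:
\begin{equation}
\label{eq:structure}
\dd u=\omega\wedge u,\qquad \dd v+\omega\wedge v=\la\kappa\wedge\theta\ra,\qquad \dd^D\theta=u\wedge\kappa,
\end{equation}
and the curvature is given by:
\begin{equation*}
R=(\dd\omega,R^D,\cK),\qquad \cK=\dd^D\kappa+\omega\wedge\kappa .
\end{equation*}
We write $\hD X=DX+\omega\otimes X$ for the connection of $S\otimes L$ in the trivialization $\ell$, and $\pi=\kappa(\ell)\in\Gamma(S)$.

The kernel of $u$ is tangent to a foliation $\cF$. The pair symmetry of $R$ gives:
\begin{equation}
\label{eq:Rl}
R(A,\ell,\cdot,\cdot)=-u(A)\,\dd\omega ,
\end{equation}
and the first Bianchi identity then gives $u\wedge\dd\omega=0$. Hence $L$ is flat along $\cF$, we have $R(X,\ell)=0$ for $X\in T\cF$, and $R^D(\cdot,\ell)=0$.

The quotient of a small plaque of $\cF$ by the integral curves of $\ell$ is a Riemannian manifold, with Levi-Civita connection $D$ and curvature $R^D|_S$. Functions with $\ell f=0$ and sections of $S$ with $D_\ell X=0$ descend to it, and we call them \emph{basic}. The operators $\grad$ and $\Delta$ refer to these quotients. Setting $\Div_SX=\sum_a\la D_{e_a}X,e_a\ra$, the divergence of $X\in\Gamma(S)$ on $(M,g)$ is:
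\begin{equation}
\label{eq:div}
\Div X=\Div_SX-\la\pi,X\ra .
\end{equation}

For every $A\in TM$, the map $Y\mapsto R^D(A,Y)$ on $S$ satisfies \eqref{eq:cyclic} by the first Bianchi identity. We set:
\begin{equation*}
p(A)=\sum_aR^D(A,e_a)e_a .
\end{equation*}
For $A\in S$, this is the Ricci endomorphism of the local quotients.

\begin{lemma}
\label{lemma:trace}
If $\J$ is a skew-symmetric $D$-parallel endomorphism of $S$, then:
\begin{equation*}
\la R^D(A,Y),\J\ra=2\la p(A),\J Y\ra\qquad (A\in TM,\ Y\in S).
\end{equation*}
\end{lemma}

\begin{proof}
Set $P=R^D(A,\cdot)$, whose values commute with $\J$. Evaluate \eqref{eq:cyclic} on $(Y,e_a,\J e_a)$ and sum over $a$. The first term gives $\la P(Y),\J\ra$ and the second gives $-\la p(A),\J Y\ra$. The third equals $-\sum_a\la P(e_a)Y,\J e_a\ra$, which is again $-\la p(A),\J Y\ra$.
\end{proof}

\subsection{The coupled types as curvature identities}

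Suppose that $\fg$ is of type 3 or 4. We apply (H1) to $\fh_S=\fh\oplus\fk$, and we extend $\varphi$ and $\psi$ by zero on $\fk$.

\begin{prop}
\label{prop:coupling}
After passing to a finite cover, $M$ carries an isotropic coframe as above, the summands $E_j$ define $D$-parallel subbundles $S_j\subset S$, and the complex structures $J_j$ are $D$-parallel. Moreover, there is a constant combination $\J=\sum_jc_jJ_j$ such that the two-form $\la R^D,\J\ra$ does not vanish identically and:
\begin{enumerate}
\item If $\fg$ is of type 3, then $\dd\omega=\la R^D,\J\ra$, and $c_j\neq0$ if and only if $\varphi(J_j)\neq0$.
\item If $\fg$ is of type 4, then $\ell$ can be chosen parallel, and there is a $D$-parallel unit section $e$ of $S$ with $\J e=0$ and $\la\cK,e\ra=\la R^D,\J\ra$.
\end{enumerate}
\end{prop}

\begin{proof}
The holonomy algebra contains an element $(0,0,X)$ with $X\neq0$, and such an element preserves only one null line. The full holonomy group normalizes the holonomy algebra, so it preserves this line. It therefore acts on $L$ by scalars $\mu$ and on $L^\perp/L$ by orthogonal maps $Q$ normalizing $\fh_S$. These permute the spaces $E_j$ with $j\neq0$ and the elements $\pm J_j$. After passing to a finite cover we may assume that $\mu>0$ and that every $Q$ fixes each $E_j$ and each $J_j$.

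A linear form on $\fh_S$ which vanishes on the commutator is of the form $\la\cdot,\J\ra$ with $\J$ central. For type 3 we apply this to $\varphi$.

For type 4, let $E$ be the space of vectors of $L^\perp/L$ which are annihilated by $\fh_S$ and orthogonal to the pure translations $\R^m$. It is invariant under every $Q$. The map $\psi$ takes values in $E$ and is the $E$-component of the translation part. This component is unchanged under conjugation by null rotations, because $\fh_S$ takes values in $E^\perp$. Therefore $\psi(QBQ^{-1})=\mu Q\psi(B)$. Choose a central $B$ such that $e=\psi(B)$ has unit length. Then $\mu Qe=e$, which forces $\mu=1$ and $Qe=e$. We define $\J$ by $\la\psi(\cdot),e\ra=\la\cdot,\J\ra$.

In both cases the stated identity holds because the curvature takes values in the holonomy algebra. Since $\J$ is a nonzero parallel element of the holonomy algebra $\fh_S$ of $D$, the Ambrose--Singer theorem shows that $\la R^D,\J\ra$ does not vanish identically.
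\end{proof}

Finite covers of closed, respectively spatially compact, manifolds are of the same kind and have the same holonomy algebra. We will pass to the cover of Proposition \ref{prop:coupling} without further mention.

\section{Averaging along the leaves}
\label{sec:averaging}

In this section we prove a divergence theorem for $\Div_S$. On a closed manifold this requires showing that the term $\la\pi,X\ra$ of \eqref{eq:div} has zero mean.

\subsection{The mean shear of the null lines}

Let $\gamma\colon[0,T]\to M$ be a geodesic with $\gamma'(0)=\ell$, and write $\gamma'(T)=\mu\ell$. Using $D$-parallel transport along $\gamma$, define:
\begin{equation*}
W=\int_0^T\pi(\gamma(t))\,\dd t\in S_{\gamma(0)} .
\end{equation*}
The multiple of $\nu$ which pairs to one with $\gamma'$ has covariant derivative $\pi$ along $\gamma$. Hence parallel transport from $\gamma(T)$ to $\gamma(0)$ maps $\mu^{-1}\nu$ and the vectors of $S_{\gamma(T)}$ to the vectors:
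\begin{equation}
\label{eq:rotated}
\nu'=\nu+W-\tfrac12|W|^2\ell,\qquad X'=X-\la W,X\ra\ell\quad(X\in S_{\gamma(0)}).
\end{equation}

\begin{lemma}
\label{lemma:shear}
Let $M$ be closed. For every $\varepsilon>0$ there is $T_0$ such that $|W|\leq\varepsilon T$ for every geodesic as above with $T\geq T_0$ and $\frac12\leq\mu\leq2$.
\end{lemma}

\begin{proof}
On the unit sphere bundle of $S$, let $\tilde\ell$ be the $D$-horizontal lift of $\ell$, and let $G$ be the vector field whose value at $X$ is the $D$-horizontal lift of $X$. Since $R^D(\ell,\cdot)=0$, we have:
\begin{equation*}
[\tilde\ell,G]=-(\la\pi,X\ra+\omega(X))\,\tilde\ell .
\end{equation*}
Hence the flow of $G$, which is complete by compactness, maps $\tilde\ell$ to positive multiples of itself.

Assume $W\neq0$, and lift $\gamma$ horizontally starting at $W/|W|$. Flowing the lift by $G$ and projecting to $M$, we obtain a map:
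\begin{equation*}
\Psi\colon[0,2/\varepsilon]\times[0,T]\to M,\qquad \Psi(0,t)=\gamma(t).
\end{equation*}
Here $X=\partial_s\Psi$ is a $D$-parallel unit section of $\Psi^*S$, and $\partial_t\Psi$ is a positive multiple of $\ell$. Since $R(X,\ell)=0$, both $\Psi^*S$ and $\Psi^*L$ are flat. Trivialize $\Psi^*S$ by parallel transport and let $\ell_0$ be the parallel section of $\Psi^*L$ extending $\gamma'$. Let $v_0$ and $\kappa_0$ be the forms $v$ and $\kappa$ on the rectangle for the normalization $\ell_0$. Equations \eqref{eq:structure} and $\cK(X,\ell)=0$ give:
\begin{equation*}
\dd\kappa_0=0,\qquad \dd v_0=\la\kappa_0,X\ra\wedge\dd s,\qquad v_0(\partial_s)=0 .
\end{equation*}
Consider the functions:
\begin{equation*}
T(s)=\int_0^Tv_0(\partial_t)\,\dd t>0,\qquad W(s)=\int_0^T\kappa_0(\partial_t)\,\dd t,
\end{equation*}
which start at $T$ and $W$. They satisfy:
\begin{equation*}
T'(s)=-\la W(s),X\ra,\qquad W'(s)=\kappa_0(\partial_s)\big|_{t=0}^{t=T}.
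\end{equation*}
The sides $t=0$ and $t=T$ are unit-speed curves tangent to $S$ of length $2/\varepsilon$. On them the ratio of $\ell_0$ to $\ell$, and hence $\kappa_0(\partial_s)$, is bounded by a constant depending only on $\varepsilon$ and the coframe. Therefore:
\begin{equation*}
0<T(2/\varepsilon)\leq T-\frac{2}{\varepsilon}|W|+C_\varepsilon ,
\end{equation*}
and it suffices to take $T_0=C_\varepsilon$.
\end{proof}

\begin{lemma}
\label{lemma:mean}
Let $M$ be closed and let $U\subset M$ be an open union of integral curves of $\ell$. Suppose that $a\colon U\to(0,\infty)$ is smooth and bounded, with $\nabla_\ell(a\ell)=0$. Then:
\begin{enumerate}
\item Almost every $x\in U$ is the initial point of a sequence of geodesic segments as above with $T_k\to\infty$, $\mu_k\to1$ and $|W_k|=o(T_k)$.
\item Every bounded basic section $X$ of $S$ on $U$ satisfies $\int_U\la\pi,X\ra\,\mathrm{vol}_g=0$.
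\end{enumerate}
\end{lemma}

\begin{proof}
The vector field $a\ell$ is complete on $U$, geodesic and divergence-free. Let $\phi_t$ be its flow. By Poincar\'e recurrence, for almost every $x$ there are $t_k\to\infty$ with $\phi_{t_k}(x)\to x$. The corresponding segments have $T_k=a(x)t_k$ and $\mu_k=a(\phi_{t_k}(x))/a(x)\to1$, so the first item follows from Lemma \ref{lemma:shear}. Since $X$ is basic, we have:
\begin{equation*}
\frac1{t_k}\int_0^{t_k}\la\pi,X\ra(\phi_t(x))\,\dd t=\frac{\la W_k,X(x)\ra}{T_k}\longrightarrow0 .
\end{equation*}
Thus the Birkhoff average of $\la\pi,X\ra$ vanishes almost everywhere, which gives the second item.
\end{proof}

\subsection{A leafwise divergence theorem}

We now treat both notions of compactness together. If $M$ is closed, we set $K=M$. If $M$ is spatially compact, we let $K$ be a smooth spacelike Cauchy hypersurface \cite{BS}, and we choose $\nu$ such that $S=TK\cap L^\perp$ along $K$. In both cases:
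\begin{itemize}
\item $K$ is compact and meets every maximal integral curve of $\ell$;
\item the sections of $S$ are tangent to $K$;
\item $u|_K$ vanishes nowhere and defines a foliation $\cF_K$ of $K$.
\end{itemize}
In the spatially compact case the leaves of $\cF_K$ are Riemannian manifolds with Levi-Civita connection $D$, and we regard every object defined on $K$ as basic.

\begin{prop}
\label{prop:divergence}
Let $U\subset K$ be an open union of leaves of $\cF_K$. Suppose that $a\colon U\to(0,\infty)$ is smooth and bounded, and that $a\ell$ is parallel along the leaves. Let $X$ be a smooth basic section of $S$ on $U$ such that $X$ and $\Div_SX$ are bounded. If $\Div_SX\geq0$, then $\Div_SX=0$.
\end{prop}

\begin{proof}
The leaves are complete for the metric induced by any Riemannian metric on $K$. Since $X$ is bounded and tangent to them, its flow is complete on $U$. Let $m$ be a smooth finite measure on $U$ for which $\Div_mX$ is bounded. Differentiating the total mass along the flow gives $\int_U\Div_mX\,\dd m=0$.

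If $M$ is closed, we take $m=\mathrm{vol}_g$. By \eqref{eq:div} and Lemma \ref{lemma:mean}, we obtain $\int_U\Div_SX\,\dd m=0$.

If $M$ is spatially compact, we take $m=|au\wedge\mathrm{vol}_S|$, which is finite because $a$ is bounded. The form $\dd(au)=(\dd a+a\omega)\wedge u$ vanishes on $U$, so $\Div_mX=\Div_SX$, and the same conclusion holds.
\end{proof}

\begin{cor}
\label{cor:nodrift}
Let $U$ and $a$ be as in Proposition \ref{prop:divergence}, and let $e$ be a unit section of $S$ on $U$ which is parallel along the leaves. If there is a smooth basic function $f$ on $U$ such that $e(f)$ is positive and bounded, then $U$ is empty.
\end{cor}

\begin{proof}
Apply the proposition to $X=\arctan(f)\,e$, for which $\Div_SX=e(f)/(1+f^2)>0$.
\end{proof}

\section{Obstructions to coupled holonomy}
\label{sec:obstructions}

\subsection{Type 4}

\begin{thm}
\label{thm:type4}
The Lorentzian factor of the holonomy algebra of a closed or spatially compact Lorentzian manifold is not of type 4.
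\end{thm}

\begin{proof}
Suppose otherwise, and let $\ell$, $e$ and $\J$ be as in Proposition \ref{prop:coupling}. Then $\omega=0$, $\dd u=0$, $R(\cdot,\ell)=0$ and $\nabla_\ell R=0$. We will prove that the two-form:
\begin{equation*}
\Xi=\la R^D,\J\ra=\la\cK,e\ra=\dd\la\kappa,e\ra
\end{equation*}
vanishes identically, which contradicts that proposition. Let $S_\J\subset S$ be the image of $\J$. It is a parallel subbundle, orthogonal to $e$, on which $\J$ is invertible.

\medskip
\noindent\emph{Step 1: the leafwise closed one-form.} Since $R(C,E)e=-\Xi(C,E)\ell$, the pair symmetry gives:
\begin{equation}
\label{eq:Re}
R(B,e,\cdot,\cdot)=u(B)\,\Xi .
\end{equation}
The first Bianchi identity yields $u\wedge\Xi=0$. As $\Xi(\cdot,\ell)=0$, we can write $\Xi=u\wedge\beta^\flat$ with $\beta\in\Gamma(S)$. Lemma \ref{lemma:trace}, applied with $A=\nu$ and with $A\in S$, gives:
\begin{equation}
\label{eq:betap}
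\beta=-2\J\,p(\nu),\qquad \la p(A),Y\ra=0\quad(A\in S,\ Y\in S_\J).
\end{equation}
Thus $\beta$ takes values in $S_\J$, on which the leafwise Ricci tensor vanishes.

Since $\Xi$ is closed, $\beta$ is basic and $D\beta$ is symmetric on $S$. In particular $\la D_e\beta,X\ra=\la D_X\beta,e\ra=0$ for $X\in S$. Hence, on the local quotients, $\beta$ is invariant under the parallel vector field $e$. It follows that, setting $q=\Div_S\beta$, the functions $\beta(q)$ and $|D_\beta\beta|$ are constant along $e$. The Bochner formula and \eqref{eq:betap} give:
\begin{equation}
\label{eq:bochner}
\tfrac12\Delta|\beta|^2=|D\beta|^2+\beta(q),\qquad D_\beta\beta=\tfrac12\grad|\beta|^2 ,
\end{equation}
where $D\beta$ denotes the leafwise derivative.

\medskip
\noindent\emph{Step 2: averaging the Bianchi identity.} In this step $(e_a)$ is a local orthonormal frame of $S_\J$. Define:
\begin{equation*}
\rho=\sum_aR(\nu,e_a,\nu,e_a),\qquad \Theta(A)=\sum_a(\nabla_AR)(\nu,e_a,\nu,e_a),\qquad \eta=2\sum_aR^D(\nu,e_a)e_a .
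\end{equation*}
The section $\eta$ is the projection of $2p(\nu)$ to $S_\J$, so $\eta=-\J^{-1}\beta$. Differentiating $\rho$, and using $\nabla\nu=\kappa$ and $R(\cdot,\ell)=0$, we obtain:
\begin{equation}
\label{eq:Theta}
\Theta=\dd\rho+\la\eta,\kappa\ra .
\end{equation}
We have $\Theta(\ell)=0$. Since $\nabla e$ takes values in $L$, differentiating \eqref{eq:Re} gives $(\nabla_AR)(B,e,\cdot,\cdot)=u(B)\nabla_A\Xi$. By the second Bianchi identity, for $X,Y\in S$:
\begin{equation*}
(\nabla_eR)(\nu,X,\nu,Y)=(\nabla_X\Xi)(\nu,Y)=\la D_X\beta,Y\ra .
\end{equation*}
Hence $\Theta(e)=q$.

We now evaluate the exterior derivative of \eqref{eq:Theta} on the pair $(e,\beta)$. The bracket $[e,\beta]$ lies in $L$, we have $D_e\eta=0$, and $\cK(e,\beta)=0$ by \eqref{eq:Re}. Therefore:
\begin{equation*}
e\big(\Theta(\beta)\big)=\beta(q)+\la\J^{-1}D_\beta\beta,\kappa(e)\ra .
\end{equation*}
The flow of $e$ on $K$ is complete, and $\Theta(\beta)$ and $\kappa(e)$ are bounded on $K$. We average the last identity over an orbit segment of length $s$ and let $s\to\infty$. The left-hand side contributes zero. Since $\beta(q)$ and $|D_\beta\beta|$ are constant along the orbit, we obtain a constant $C$ such that on $K$:
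\begin{equation}
\label{eq:drift}
|\beta(q)|\leq C\,\big|\grad|\beta|^2\big| .
\end{equation}

\medskip
\noindent\emph{Step 3: $\beta$ is parallel along the leaves.} By \eqref{eq:bochner} and \eqref{eq:drift}, the basic function $f=|\beta|^2$ satisfies:
\begin{equation}
\label{eq:subsolution}
\Delta f+2C|\grad f|\geq2|D\beta|^2 .
\end{equation}
The second term can be written as a linear first-order term with bounded coefficients. By the strong maximum principle, $f$ is constant on every leaf of $\cF_K$ on which it attains its supremum.

The foliation $\cF_K$ is defined by a closed nowhere vanishing one-form on a compact connected manifold. Hence its leaves are either all compact or all dense. In the first case $f$ is constant on each leaf. In the second case $f$ is constant on the leaf through a point where it is maximal on $K$, and hence on all of $K$. In both cases \eqref{eq:subsolution} gives $D\beta=0$ along the leaves on $K$, and therefore on $M$, because $D\beta$ is basic.

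\medskip
\noindent\emph{Step 4: $\beta$ vanishes.} Set $Y=\J\beta$ and $\chi=D_\nu Y$. Since $Y$ is parallel along $\cF$, we have $DY=u\otimes\chi$. Differentiating and using $\dd u=0$, we obtain:
\begin{equation*}
D_X\chi=-R^D(\nu,X)Y\qquad(X\in T\cF).
\end{equation*}
Thus $\chi$ is basic, and by \eqref{eq:betap}:
\begin{equation*}
\Div_S\chi=\la p(\nu),\J\beta\ra=\tfrac12|\beta|^2 .
\end{equation*}
Proposition \ref{prop:divergence}, with $U=K$ and $a=1$, shows that $\beta=0$ on $K$. Since $\beta$ is basic, it vanishes on $M$. Hence $\Xi=0$, as required.
\end{proof}

\subsection{Type 3 on closed manifolds}

The obstruction follows from a stronger statement, in which the coupling plays no role.

\begin{thm}
\label{thm:flatL}
Let $L$ be a parallel null line bundle on a closed Lorentzian manifold. If the curvature two-form $\Omega^L$ of $L$ satisfies $\Omega^L(\cdot,\ell)=0$ for every $\ell\in L$, then $L$ is flat. In particular, the Lorentzian factor of the holonomy algebra of a closed Lorentzian manifold is not of type 3.
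\end{thm}

\begin{proof}
After passing to a double cover we have an isotropic coframe, and $\Omega^L=\dd\omega$. For type 3, Proposition \ref{prop:coupling} gives $\dd\omega=\la R^D,\J\ra\not\equiv0$, and we know that $R^D(\cdot,\ell)=0$. Hence the second assertion follows from the first.

Since $u\wedge\dd\omega=0$, the hypothesis means that $\dd\omega=u\wedge\beta^\flat$ with $\beta\in\Gamma(S)$. As $\dd\omega$ is closed, $\hD_\ell\beta=0$. Hence $U=\{\beta\neq0\}$ and $a=|\beta|$ satisfy the hypotheses of Lemma \ref{lemma:mean}.

\medskip
\noindent\emph{Step 1: the curvature along a null line.} Differentiating \eqref{eq:Rl} gives $(\nabla_AR)(B,\ell,\cdot,\cdot)=-u(B)\nabla_A\dd\omega$. By the second Bianchi identity:
\begin{equation*}
(\nabla_\ell R)(A,B,\cdot,\cdot)=u(B)\nabla_A\dd\omega-u(A)\nabla_B\dd\omega,\qquad \nabla_A\dd\omega=u\wedge(\hD_A\beta)^\flat .
\end{equation*}
Up to the symmetries of a curvature tensor, the only nonzero components of $\nabla_\ell R$ are therefore:
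\begin{equation*}
(\nabla_\ell R)(\nu,X,\nu,Y)=-\la\hD_X\beta,Y\ra\qquad(X,Y\in S).
\end{equation*}
On a plaque we may normalize $\ell$ to be parallel. Then $\beta$ and its leafwise derivative are basic, so $\nabla_\ell R$ is parallel along $\ell$. Consequently, for a geodesic $\gamma$ with $\gamma'(0)=\ell_x$, the parallel transport of $R_{\gamma(T)}$ to $x$ is:
\begin{equation*}
R_T=R_x+T\,(\nabla_\ell R)_x .
\end{equation*}

\medskip
\noindent\emph{Step 2: $\beta$ is parallel along the leaves.} Let $x\in U$ be a point as in the first item of Lemma \ref{lemma:mean}, and let $T$, $W$ run through the corresponding sequence. By compactness of $M$, the components of $R_T$ on the vectors \eqref{eq:rotated} are bounded. Using \eqref{eq:Rl} and $\dd\omega=u\wedge\beta^\flat$, for fixed $X,Y,Z\in S_x$ we compute:
\begin{align*}
R_T(\nu',X',Y',Z')&=R(\nu,X,Y,Z)+R(W,X,Y,Z),\\
R_T(\nu',X',\nu',Y')&=-T\la\hD_X\beta,Y\ra+R(W,X,W,Y)+O(1+|W|).
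\end{align*}
The first line shows that $R(W,\cdot,\cdot,\cdot)$ is bounded on $S_x$, so $R(W,X,W,Y)=O(|W|)$. The second line then gives $T\la\hD_X\beta,Y\ra=O(1+|W|)=o(T)$.

Hence the leafwise derivative $\hD\beta$ vanishes almost everywhere on $U$, and by continuity on its closure. It also vanishes on the complement of the closure, where $\beta=0$.

\medskip
\noindent\emph{Step 3: $\beta$ vanishes.} By Step 2, the set $U$ is a union of leaves, along which $a\ell$ and $e=\beta/|\beta|$ are parallel. The connection form of $L$ in the trivialization $a\ell$ vanishes on $T\cF$, so it equals $-f\,au$ for a smooth function $f$ on $U$. The form $au$ is closed. Therefore:
\begin{equation*}
au\wedge\dd f=\dd\omega=au\wedge e^\flat .
\end{equation*}
Thus $f$ is basic and $e(f)=1$. By Corollary \ref{cor:nodrift} the set $U$ is empty, that is, $\dd\omega=0$.
\end{proof}

\subsection{Type 3 on spatially compact manifolds}

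The null lines of a spatially compact manifold do not recur, and type 3 does occur there. The obstruction which remains is the following.

\begin{thm}
\label{thm:symmetric}
If the Lorentzian factor of the holonomy algebra of a spatially compact Lorentzian manifold is of type 3, then $\varphi$ vanishes on every symmetric K\"ahler factor of $\fh$.
\end{thm}

\begin{proof}
Suppose that $\fh_j$ is a symmetric K\"ahler factor with $\varphi(J_j)\neq0$, so that $\J$ is invertible on $S_j$. Write $J=J_j$, let $\theta_j$ be the projection onto $S_j$, and let $F$ be the curvature of $D$ on $S_j$. The tensor $R^j$ defines a parallel tensor on $S_j$. We will prove that $F=0$. This contradicts the Ambrose--Singer theorem, because $\fh_j\neq0$.

\medskip
\noindent\emph{Step 1: the curvature of $S_j$.} The values of $R^D$ preserve $S_j$, so \eqref{eq:cyclic} gives $F(A,Y)=0$ for $Y\in S$ orthogonal to $S_j$. By (H3), it follows that $F(A,Y)=R^j(\theta_jp(A),\theta_jY)$ for all $Y\in S$. For $A\in T\cF$, Lemma \ref{lemma:trace} gives:
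\begin{equation*}
2\la p(A),\J Y\ra=\dd\omega(A,Y)=0,
\end{equation*}
so $\theta_jp(A)=0$. Setting $y=\theta_jp(\nu)$, we obtain:
\begin{equation}
\label{eq:F}
F=u\wedge R^j(y,\theta_j).
\end{equation}

\medskip
\noindent\emph{Step 2: the derivative of $y$.} By \eqref{eq:structure} and \eqref{eq:F}, the identity $\dd^DF=0$ reads:
\begin{equation*}
R^j(\hD_Xy,\theta_jY)=R^j(\hD_Yy,\theta_jX)\qquad(X,Y\in T\cF).
\end{equation*}
If $\theta_jX=0$, this gives $\hD_Xy=0$. Let $\mathsf{A}$ be the endomorphism $X\mapsto\hD_Xy$ of $S_j$. Since the values of $R^j$ span $\fh_j$, the pair symmetry of $R^j$ turns the identity into:
\begin{equation*}
B\mathsf{A}+\mathsf{A}^{\mathrm t}B=0\qquad(B\in\fh_j).
\end{equation*}
Taking $B=J$ gives $\mathsf{A}^{\mathrm t}=J\mathsf{A}J$. Substituting back, we find that $\mathsf{A}$ commutes with $JB$ for every $B\in\fh_j$. Taking commutators, it also commutes with $\fh_j'=[\fh_j,\fh_j]$.

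The algebra $\fh_j'$ is nonzero because $\fh_j\neq\fu(1)$, so $\fh_j'S_j=S_j$ by irreducibility. For $B\in\fh_j'$ we have $\mathsf{A}JB=JB\mathsf{A}=J\mathsf{A}B$. Hence $\mathsf{A}$ commutes with $J$, and so with all of $\fh_j$. It follows that $\mathsf{A}^{\mathrm t}=-\mathsf{A}$, and Schur's lemma gives $\mathsf{A}=cJ$ for a smooth function $c$. Thus:
\begin{equation*}
\hD_Xy=c\,J\theta_j(X)\qquad(X\in T\cF).
\end{equation*}
The bundle $S_j\otimes L$ is flat along $\cF$. Differentiating once more, we obtain $(\dd c+c\,\omega)\wedge J\theta_j=0$ on $T\cF$. Since $S_j$ has rank $d\geq2$, the section $c\ell$ is parallel along the leaves.

\medskip
\noindent\emph{Step 3: $y$ is parallel along the leaves.} Let $U=K\cap\{c\neq0\}$ and $a=|c|$. On $U$, the section $Y=-Jy/c$ satisfies $D_XY=\theta_j(X)$ along the leaves. Therefore:
\begin{equation*}
\Div_S\frac{Y}{\sqrt{1+|Y|^2}}=\frac{d+(d-1)|Y|^2}{(1+|Y|^2)^{3/2}}>0 .
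\end{equation*}
By Proposition \ref{prop:divergence} the set $U$ is empty. Hence $c=0$ on $K$, and so on $M$.

\medskip
\noindent\emph{Step 4: $y$ vanishes.} On the open set $\{y\neq0\}$, set $a=|y|$ and $e=y/|y|$. Both $a\ell$ and $e$ are parallel along the leaves. Hence $au$ is closed and $De=au\otimes\chi$ for a section $\chi$ of $S_j$. Differentiating and using \eqref{eq:F}, we obtain $D_X\chi=-R^j(e,\theta_jX)e$ for $X\in T\cF$. The function $f=\la\chi,Je\ra$ thus satisfies:
\begin{equation*}
(Je)(f)=\la R^j(e,Je)Je,e\ra ,
\end{equation*}
which is positive and bounded. Corollary \ref{cor:nodrift}, applied to $Je$, shows that $y=0$ on $K$. Since $\hD_\ell y=0$, it follows that $y=0$ on $M$, and hence $F=0$.
\end{proof}

\section{Realization of the remaining algebras}
\label{sec:realization}

The metrics of this section have the Walker form used in \cite{BBI,GalaevMetrics,Bazaikin}. Let $(N,g_N)$ be a closed Riemannian $n$-manifold with Levi-Civita connection $D^N$, and let $\alpha\in\Omega^1(N)$. Let $r\in\R$ and $s\in S^1$ be coordinates, and let $H$ be a smooth function on $\R\times N$. On $\R\times S^1\times N$ we consider:
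\begin{equation}
\label{eq:model}
g=u\otimes v+v\otimes u+g_N,\qquad u=\dd s,\qquad v=\dd r+\alpha+\tfrac12H\,\dd s .
\end{equation}
Here $\ell=\partial_r$, $\nu=\partial_s-\frac12H\partial_r$ and $S\simeq TN$. Define $\Omega$ by $\la\Omega X,Y\ra=\frac12\dd\alpha(X,Y)$. Equations \eqref{eq:structure} are solved by:
\begin{equation*}
\omega=\tfrac12\partial_rH\,\dd s,\qquad D=D^N+\dd s\otimes\Omega,\qquad \kappa=\Omega\theta-\tfrac12\dd s\otimes(\grad_NH-\partial_rH\,\alpha^\sharp).
\end{equation*}
In particular:
\begin{equation}
\label{eq:modelcurv}
\dd\omega=\tfrac12\,\dd(\partial_rH)\wedge\dd s,\qquad R^D=R^N+D^N\Omega\wedge\dd s .
\end{equation}
Suppose that on some open set $\alpha=0$ and $H=H_0+H_1(r)$ with $H_0\in C^\infty(N)$. There we have:
\begin{equation}
\label{eq:translations}
R(X,\nu)=(0,0,-\tfrac12D^N_X\grad_NH_0)\qquad(X\in S).
\end{equation}
If the Hessian of $H_0$ is nondegenerate at a point of this set, then the holonomy algebra contains $\R^n$.

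Finally, $g^{-1}(\dd r,\dd r)=|\alpha|^2-H$. After adding a large constant to $H$, the function $r$ is temporal on a slab around $\Sigma=\{r=0\}$, so $\Sigma$ is a compact acausal spacelike hypersurface of that slab. Its domain of dependence is then an open neighborhood of $\Sigma$ which is globally hyperbolic with Cauchy hypersurface $\Sigma$ \cite[Chapter 14]{ONeill}. Below we only use the curvature at points of $\Sigma$ and parallel transport within $\Sigma$.

\begin{proof}[Proof of Theorems \ref{thm:closed} and \ref{thm:spatial}]
Necessity follows from Theorems \ref{thm:type4}, \ref{thm:flatL} and \ref{thm:symmetric}, together with (H1). For sufficiency, we can take products with closed Riemannian manifolds by (H2), so it is enough to realize the Lorentzian factor $\fg$.

\medskip
\noindent\emph{The trivial and irreducible factors.} The zero algebra is realized by a timelike circle or line. For $k\geq1$, a flat Lorentzian torus of dimension $k+1$ can be modified in a small ball so as to contain an open set of nonzero constant curvature. Its holonomy algebra is then $\so(1,k)$. De Sitter space gives a spatially compact example.

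\medskip
\noindent\emph{Types 1 and 2.} Choose $N$ with holonomy algebra $\fh$, set $\alpha=0$, and let $H_0$ have nondegenerate Hessian at some point. Then $D=D^N$, so the holonomy algebra contains $\R^n$, projects onto $\fh$ and lies in $(\R\oplus\fh)\ltimes\R^n$.

For $H=H_0$ we have $\omega=0$, and we obtain type 2. For $H=H_0+\cos r$, the operator $R(\ell,\nu)$ at $r=0$ has a nonzero component in $\R$ and none in $\so(n)$, so we obtain type 1. Both metrics descend to the closed manifold $\R/2\pi\mathbb{Z}\times S^1\times N$, and both restrict to spatially compact neighborhoods of $\Sigma$.

\medskip
\noindent\emph{Type 3.} By hypothesis we can write:
\begin{equation*}
\fh=\fh_0\oplus\bigoplus_j\fu(m_j),\qquad \varphi=\la\cdot,\J\ra,\qquad \J=\sum_jc_jJ_j ,
\end{equation*}
where $J_j$ spans the center of $\fu(m_j)$. Let $N$ be the product of a closed manifold with holonomy algebra $\fh_0$ and of flat complex tori $T_j$ of dimension $m_j$. For functions $f_j\in C^\infty(T_j)$, set:
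\begin{equation*}
\alpha=\sum_j\dd^cf_j,\qquad H=H_0+2r\la\Omega,\J\ra .
\end{equation*}
The forms $\dd\dd^cf_j$ have type $(1,1)$, so $\Omega$ takes values in $\bigoplus_j\fu(m_j)$ and the holonomy algebra of $D$ lies in $\fh$. Equation \eqref{eq:modelcurv} gives $\dd\omega=\la R^D,\J\ra$. By the Ambrose--Singer theorem, the holonomy algebra of $g$ lies in the prescribed algebra of type 3.

Choose complex linear functions $\zeta$ on $\mathbb{C}^{m_j}$ such that the forms $\mathrm{i}\,\dd\zeta\wedge\dd\bar\zeta$ span the real $(1,1)$-forms. Let $f_j$ equal $\mathrm{Re}(\zeta^2\bar\zeta)$ in flat coordinates on a small ball, with one ball for each $\zeta$, and let it vanish on a further ball. The operators $R^D(X,\nu)=D^N_X\Omega$ with $X$ tangent to $T_j$ then span $\fu(m_j)$, and $D$ is trivial on $TT_j$ along $N$. Hence the holonomy algebra projects onto $\fh$.

Choose $H_0$ with nondegenerate Hessian at a point near which every $f_j$ vanishes. By \eqref{eq:translations}, the holonomy algebra contains $\R^n$, so it is the prescribed algebra. Restricting to the domain of dependence of $\Sigma$ completes the proof.
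\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closedgroup}]
By Theorem \ref{thm:closed}, the restricted holonomy group is the product of a compact group with one of the groups $\{1\}$, $\mathrm{SO}_0(1,k)$, $(\R_{>0}\times G)\ltimes\R^n$ or $G\ltimes\R^n$. Here $G\subset\mathrm{SO}(n)$ is compact and connected by \cite{BL}. Compact linear groups are real algebraic, so each of these products is the identity component of a real algebraic group.
\end{proof}

\begin{remark}
\label{rem:nonclosed}
Corollary \ref{cor:closedgroup} fails for spatially compact manifolds. Take type 3 with $\fh=\fu(1)\oplus\fu(1)$ and $\varphi(B_1,B_2)=B_1+\sqrt2\,B_2$. The kernel of $\varphi$ exponentiates to a dense line in the torus $\mathrm{U}(1)\times\mathrm{U}(1)$, so the corresponding connected group is not closed. By Theorem \ref{thm:spatial}, it is the restricted holonomy group of a spatially compact six-manifold.
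\end{remark}

\end{document}
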